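\documentclass[journal,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{PDAs for Coded Caching with Polynomial Subpacketization and Asymptotically Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In coded caching, the Maddah-Ali--Niesen scheme serves $K$ users, each storing a fraction $\mu$ of the library, at a rate below $(1-\mu)/\mu$. It does so by splitting every file into exponentially many parts. Placement delivery arrays (PDAs) with linear subpacketization cannot have constant rate, and it has been open whether polynomial subpacketization is enough. We show that it is, with an arbitrarily small loss in rate. For every $\mu\in(0,1)$ and $\eps>0$ there is a constant $C$ such that, for all $K\ge2$, some PDA has $K$ users, memory ratio at most $\mu$, rate at most $(1-\mu)/\mu+\eps$ and subpacketization at most $K^C$. As a consequence, there are $n$-vertex graphs whose edges split into $n^{\Omega(1)}$ induced matchings of size $(1/4-\eps)n$. This settles a long-standing question on Ruzsa--Szemer\'edi graphs, where the best known number of linear-size induced matchings was $n^{\Omega(1/\log\log n)}$. The construction is randomized and recursive, and the exponent $C$ is very large.
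\end{abstract}

\section{Introduction}
The demand on a content network varies sharply over the day. Caches at the users let a server move part of its load to the quiet hours. They are filled before the demands are known, and only the missing content is sent later. The basic question is how far a given amount of memory can reduce this later transmission.

Maddah-Ali and Niesen (M-N) showed that coded multicasting changes the answer qualitatively \cite{MN}. When each of $K$ users stores a fraction $\mu$ of the library and $K\mu$ is an integer, their scheme has rate $K(1-\mu)/(1+K\mu)$. This stays below $(1-\mu)/\mu$ however large $K$ is. With at least $K$ files, no scheme with uncoded placement does better \cite{WTP,YMA}.

The price is the \emph{subpacketization} $f$, the number of parts in a file, which equals $\binom{K}{K\mu}$. Most attempts to lower it use the placement delivery arrays (PDAs) of Yan \emph{et al.} \cite{YCTC}, or equivalent hypergraphs and graphs. Shangguan, Zhang and Ge asked for the least $f$ that allows a constant rate at a fixed memory ratio \cite{SZG}. They proved that linear $f$ is too small for PDAs and that subexponential $f$ suffices. At $f=K$, the graphs of Alon, Moitra and Sudakov give rate $K^\delta$ for any $\delta>0$ \cite{AMS,STD}. Aravind, Sarvepalli and Thangaraj obtained good tradeoffs for moderate $K$ through recursive lifting and randomized search \cite{AST}, and work on linear subpacketization continues \cite{YCWC,WPCWC}. The best rate attainable with polynomial $f$ has remained unknown \cite{SCS}.

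The same question is older in graph theory. The $K$ columns of a PDA are edge-disjoint induced matchings in a bipartite graph, and at constant rate and memory ratio these matchings have linear size. Graphs that split into induced matchings go back to Ruzsa and Szemer\'edi \cite{RS}. Fischer \emph{et al.} constructed $n$-vertex graphs with $n^{\Omega(1/\log\log n)}$ induced matchings of linear size \cite{FLN}, and Goel, Kapralov and Khanna raised the size to $(1/4-\eps)n$ \cite{GKK}. Whether there can be $n^{\Omega(1)}$ such matchings is a well-known open problem \cite[Sec.~6.2]{CF}, and the count in \cite{FLN} is still the best in the literature \cite{LNNS}. Table~\ref{tab:schemes} compares these constructions with ours.

\begin{table}[t]
\caption{Parameters of some PDA schemes as $K$ grows, with the other parameters fixed.}
\label{tab:schemes}
\centering
\begin{tabular}{|l|c|c|c|}
\hline
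\textbf{Construction} & \textbf{Memory ratio} & \textbf{Rate} & \textbf{Subpacketization}\\ \hline
Maddah-Ali--Niesen \cite{MN} & any $\mu$ & $<(1-\mu)/\mu$ & $\exp(\Theta(K))$\\ \hline
Yan \emph{et al.} \cite{YCTC} & $1/q$ & $q-1$ & $q^{K/q-1}$\\ \hline
Shangguan \emph{et al.} \cite{SZG} & $1-(1-1/q)^t$ & $(q-1)^t$ & $\exp(\Theta(K^{1/t}))$\\ \hline
Alon \emph{et al.} \cite{AMS}, Shanmugam \emph{et al.} \cite{STD} & $o(1)$ & $K^\delta$ & $K$\\ \hline
Aravind \emph{et al.}, $2^r$-lifting \cite{AST} & $\approx1-(r+1)2^{-r}$ & $\approx(r+1)4^{-r}K$ & $K$\\ \hline
Graphs of \cite{FLN,GKK}, read as PDAs & $1/2+\eps$ & $\le 1$ & $K^{O(\log\log K)}$\\ \hline
Theorem~\ref{th:main} & any $\mu$ & $\le(1-\mu)/\mu+\eps$ & $K^{O(1)}$\\ \hline
\end{tabular}
\end{table}

In this work we answer both questions. The contributions are as follows.
\begin{enumerate}[label=\roman*)]
\item We reduce the design of PDAs to the design of one random row and the symbols it produces. The subpacketization is exponential in the entropy of a symbol (Theorem~\ref{th:model}).
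\item We give a recursive construction in which this entropy is $O(\log K)$ (Theorem~\ref{th:construction}).
\item We deduce that polynomial subpacketization suffices to approach the M-N rate at every memory ratio (Theorem~\ref{th:main}).
\item We obtain graphs with polynomially many induced matchings of linear size (Corollary~\ref{cor:RS}).
\end{enumerate}
The result is asymptotic. Its exponent is far too large to compete with \cite{AST} for moderate $K$.

Several ingredients are borrowed. Moving along nearly orthogonal directions and testing an inner product against a window is the idea of \cite{FLN,GKK}. The use of points on a circle goes back to Behrend \cite{Behrend}. The second-moment identity for Gaussian mixtures \cite{IS}, dithered quantization \cite{Schuchman} and products of Reed--Solomon codes are standard. To our knowledge, the recursion, its shared registers and its reuse of memory are new.

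Section~\ref{sec:prelim} fixes the setting, and Section~\ref{sec:models} turns random rows into PDAs. Section~\ref{sec:blocks} gives two building blocks. The construction is described in Section~\ref{sec:construction} and analysed in Section~\ref{sec:analysis}. Section~\ref{sec:results} states the results, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelim}
\subsection{Coded caching}
A server has $N$ files of equal size and a broadcast link to $K$ users. Before the demands are known, it fills a cache of $M$ files' worth of data at each user. Every user then asks for one file, and the server broadcasts $R$ files' worth of data. Each user must recover its file from the broadcast and its own cache. We call $M/N$ the memory ratio and $R$ the rate.

\subsection{Coded caching schemes from PDAs}
A $(K,f,Z,S)$ \emph{PDA} is an $f\times K$ array whose cells hold either a star or one of $S$ integers, subject to three conditions.
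\begin{enumerate}[label=C\arabic*.]
\item Every column has exactly $Z$ stars.
\item Each of the $S$ integers is used.
\item (Blackburn property) If distinct cells $(x,j)$ and $(x',i)$ hold the same integer, then $(x,i)$ and $(x',j)$ hold stars.
\end{enumerate}
\begin{theorem}[Coded caching schemes from PDAs \cite{YCTC}]\label{th:yan}
For every $N$, a $(K,f,Z,S)$ PDA gives a scheme for $K$ users with uncoded placement, subpacketization $f$, $M/N=Z/f$ and $R=S/f$.
\end{theorem}

\subsection{Notation}
We write $\log$ for the binary logarithm, $\|\cdot\|$ for the Euclidean norm and $\tv$ for total variation distance. Constants in $O(\cdot)$, and the constant $\kappa>0$, are absolute unless we say otherwise.

For a nonnegative vector $v$ and a mesh $\Delta>0$, the \emph{random rounding} $\rd_\Delta(v)$ has coordinates $\Delta\lfloor v_t/\Delta+U_t\rfloor$. The \emph{seeds} $U_t$ are independent and uniform on $[0,1)$. The rounding is nonnegative and has mean $v$. Its $t$-th coordinate has error at most $\Delta$ and variance at most $\Delta v_t$.

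A random vector $g$ is \emph{nearly Gaussian} if its coordinates are independent and symmetric, and each lies within $1/2$ of some standard Gaussian variable. For a unit vector $v$, the variable $\ip vg$ then has sub-Gaussian norm $O(1)$, and $\E|\ip vg|\le2$. We use Hoeffding's inequality in the following form \cite[Sec.~2.6]{Vershynin}. If $\Sigma$ is a sum of $q$ independent variables of sub-Gaussian norm $O(W)$, then
\begin{equation}\label{eq:hoeffding}
\Pr[\,|\Sigma-\E\Sigma|>a\,]\le2\exp(-\kappa a^2/(qW^2)).
\end{equation}

\section{PDAs from random rows}\label{sec:models}
A \emph{$(K,H,\eps)$-model} consists of the following data.
\begin{itemize}
\item A random \emph{row} $X$, and a distribution $P$ of entropy at most $H$ bits on a countable set of \emph{symbols}.
\item A symbol $Y=Y(X,j,\lambda)$ for each of $K$ users $j$ and each $\lambda\in[0,1]$. We call $j$ the \emph{sender}.
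\item For each row $x$, a set of users that it \emph{accepts}, and a \emph{phase} $\theta_x(i)\in\RR/\ZZ$ for every user $i$. Each symbol $y$ likewise has a set of accepted users and phases $\theta_y(i)$.
\end{itemize}
The triple $(X,j,\lambda)$ is \emph{clean} if $X$ and $Y$ both accept $j$, the difference $\theta_Y(j)-\theta_X(j)$ is within $\eps$ of $\lambda$, and $\theta_Y(i)-\theta_X(i)$ is within $\eps$ of $0$ for every user $i\ne j$ accepted by both. We require three properties, for all $j$ and $\lambda$.
\begin{enumerate}[label=P\arabic*.]
\item The law of $Y(X,j,\lambda)$ is within total variation distance $\eps$ of $P$.
\item $\Pr[\theta_X(j)\in I]\ge|I|-\eps$ for every arc $I$.
\item $(X,j,\lambda)$ is clean with probability at least $1-\eps$.
\end{enumerate}

\begin{theorem}[PDAs from models]\label{th:model}
Let $0<\mu<1$ and $0<\eps\le\min\{\mu,1-\mu\}/8$, and put $\Gamma=2^{H/\eps}$. A $(K,H,\eps)$-model yields a $(K,f,Z,S)$ PDA with
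\[
f=\lceil\eps^{-2}\Gamma^2\ln(4K\Gamma)\rceil,\qquad \frac Zf\le\mu+O(\eps/\mu),\qquad \frac Sf\le\frac{1-\mu}{\mu-2\eps}+\eps .
\]
\end{theorem}
\begin{proof}
Put $I=[\mu+2\eps,1-2\eps]$ and $R_0=(1-\mu)/(\mu-2\eps)$. Take $f$ independent copies of $X$ as rows. For each cell $(x,j)$ with $\theta_x(j)\in I$, draw $\lambda$ uniformly among the values with $\theta_x(j)+\lambda\in[\eps,\mu-\eps]$ modulo $1$. These values have measure $\mu-2\eps$. If $(x,j,\lambda)$ is clean, the cell \emph{proposes} the symbol $Y(x,j,\lambda)$.

Let $p_j(y)$ be the probability that a cell of column $j$ proposes $y$. By P2 and P3, $\sum_yp_j(y)\ge1-\mu-O(\eps/\mu)$. A proposal of $y$ forces $\theta_y(j)-\lambda\in[\mu,1]$ modulo $1$, so
\[
p_j(y)\le\frac1{\mu-2\eps}\int_0^1\one\big[\theta_y(j)-\lambda\in[\mu,1]\big]\Pr[Y(X,j,\lambda)=y]\,d\lambda .
\]
With P1 this gives $\sum_y\max\{p_j(y)-R_0P(y),0\}\le\eps/(\mu-2\eps)$. Call $y$ \emph{heavy} if $P(y)\ge1/\Gamma$. There are at most $\Gamma$ heavy symbols. By Markov's inequality for $\log(1/P(y))$, the others have $P$-mass at most $\eps$. Hence
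\begin{equation}\label{eq:heavy}
\sum_{y\text{ heavy}}\min\{p_j(y),R_0P(y)\}\ge1-\mu-O(\eps/\mu).
\end{equation}
By Hoeffding's inequality and a union bound, we can fix an outcome in which, for every $j$ and every heavy $y$, at least $fp_j(y)-\eps f/\Gamma$ cells of column $j$ propose $y$.

Reserve $\lceil R_0fP(y)\rceil$ integers for each heavy $y$. This uses at most $R_0f+\Gamma\le(R_0+\eps)f$ integers. In each column, give distinct integers of $y$ to as many of the cells proposing $y$ as possible. Put stars in all other cells. By \eqref{eq:heavy}, each column has at most $(\mu+O(\eps/\mu))f$ stars.

Suppose distinct cells $(x,j)$ and $(x',i)$ hold the same integer, belonging to $y$. Then $i\ne j$. Since $(x',i)$ proposed $y$, the symbol $y$ accepts $i$ and $\theta_y(i)\in[0,\mu]$. If $(x,i)$ were not a star, $x$ would accept $i$ and $\theta_x(i)$ would lie in $I$. The two arcs are $2\eps$ apart, which contradicts the cleanliness of the proposal in $(x,j)$. So $(x,i)$ is a star, and by symmetry so is $(x',j)$. Finally, replace integers by stars until all columns have as many stars as the column with the most, and discard unused integers.
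\end{proof}

\section{Building blocks}\label{sec:blocks}
\subsection{Two codes}
\begin{lemma}[Sharp and compact codes]\label{lm:codes}
Let $h\ge16$, and suppose that $\log h$ is an integer dividing $\ell$. The $\ell$-bit strings can be mapped to nonnegative unit vectors in $\RR^d$ in each of the following ways.
\begin{enumerate}
\item (Sharp code) $d=\ell h^2$, and distinct strings have inner product at most $8/h$.
\item (Compact code) $d=8\ell/\log h$, all entries are at most $\sqrt{2/d}$, and distinct strings have inner product at most $1-1/(2h^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases choose $2^\ell$ words over $\{0,\dots,h-1\}$ greedily. A random word of length $\ell h$ agrees with a given one in at least $8\ell$ places with probability at most $(e/8)^{8\ell}<2^{-\ell}$. Replacing each entry by its indicator vector and normalizing gives the sharp code.

A random word of length $t=4\ell/\log h$ agrees with a given one in at least $t/2$ places with probability at most $2^th^{-t/2}\le2^{-\ell}$. Replace the entry $a$ by $t^{-1/2}(\cos\frac{\pi a}{2h},\sin\frac{\pi a}{2h})$. Since $\cos\frac\pi{2h}\le1-h^{-2}$, this gives the compact code.
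\end{proof}

\begin{example}\label{ex:FLN}
Let $K=2^L$ and let $v(\cdot)$ be the sharp code on $L$ bits. Take $X$ standard Gaussian in $\RR^d$. Let $Y$ be $X+\lambda v(j)/h$, rounded to the mesh $1/(h^2\sqrt d)$. Accept all users, and put $\theta_x(i)=h\ip{v(i)}x$ and $\theta_y(i)=h\ip{v(i)}y$. This is a model with $\eps=O(1/h)$, and it is a Gaussian form of the constructions in \cite{FLN,GKK}. For fixed $h$ its entropy is of order $L\log L$, because of the fine mesh. Our task is to remove the factor $\log L$.
\end{example}

\subsection{Hiding a random shift}
The next lemma says that a Gaussian vector hides a shift made at a few random places, apart from the mean of that shift.

\begin{lemma}[Hiding]\label{lm:hiding}
Let $G$ be a standard Gaussian vector. Let $b$ be independent of $G$ and a sum of $k$ independent vectors that use disjoint sets of coordinates. Suppose each summand has the form $a_c+e_c$, where $c$ is uniform on a set of $Q$ choices, and the following hold.
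\begin{enumerate}
\item The vectors $a_c$ are fixed, $\|a_c\|^2=\tau$, and no other choice uses the coordinates supporting $a_c$.
\item Given $c$, the noise $e_c$ has mean zero and consists of components $e^r_c=(e^r_{c,t})_t$. For each $r$ the choices fall into classes of size $W_r$. The choices in one class put their $r$-th components on the same coordinates. Different classes and different $r$ use disjoint coordinates.
\item Given $c$, the tuples $(e^r_{c,t})_r$ are independent for different $t$. Also $|e^r_{c,t}|\le\eta_r$ and $\E(e^r_{c,t})^2\le\eta_r\,q^r_{c,t}$, for vectors $q^r_c$ of norm at most $1$.
\end{enumerate}
Put $\eta=\sum_r\sqrt{W_r}\,\eta_r$. If $\tau,\eta\le1/10$, then
\[
\tv(G+b,\;G+\E b)=O\big((\tau+\eta)\sqrt{k/Q}\big).
\]
\end{lemma}
\begin{proof}
Let $b'$ be an independent copy of $b$. Integrating the product of two Gaussian likelihood ratios shows that the $\chi^2$-divergence of $G+b$ from $G+\E b$ is $\E\exp\ip{b-\E b}{b'-\E b}-1$. The expectation factors over the $k$ summands, so consider one of them. Write $J=\one[c=c']-1/Q$, where primes refer to $b'$. The contribution of this summand to the inner product is
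\[
U=\tau J+V,\qquad V=J\ip{e_c}{a_c}+J\ip{e'_{c'}}{a_{c'}}+\ip{e_c}{e'_{c'}} .
\]
Fix $c$ and $c'$, and collect the terms of $V$ with index $t$ into $V_t$. The $V_t$ are independent, have mean zero, and satisfy $|V_t|\le2\eta\sqrt\tau+\eta^2\le1$. Hence $\E[e^V\mid c,c']\le e^{\nu^2}$, where $\nu^2=\sum_t\E[V_t^2\mid c,c']$. By the Minkowski and Cauchy--Schwarz inequalities,
\[
\nu\le2|J|\,\eta\sqrt\tau+\sum_r\eta_r\,\one[c,c'\text{ lie in the same class for }r]\le2\eta .
\]
Now average over $c$ and $c'$. We have $\E J=0$ and $\E J^2\le1/Q$, and the $r$-th indicator has mean $W_r/Q$. Another use of Minkowski's inequality gives $\E\nu^2\le4\eta^2/Q$. Since $|\tau J+\nu^2|\le1$,
\[
\E e^U\le1+\E\nu^2+\E(\tau J+\nu^2)^2\le1+O\big((\tau^2+\eta^2)/Q\big).
\]
Multiply over the summands and use $\tv\le\min\{1,\sqrt{\chi^2}\}$.
\end{proof}

\section{Recursive construction}\label{sec:construction}
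We first describe the plan. Each user is encoded as a word with $n$ sites. Instead of the dense shift in Example~\ref{ex:FLN}, the sender makes a sparse shift on only $O(\sqrt n)$ \emph{active} sites. A constant mesh is then enough. Two things must be guaranteed about any other user accepted by both $X$ and $Y$.

First, the sparse shift must act on this user almost as the dense shift would on those sites. Auxiliary registers ensure this. They are cheap because many sites share each of them.

Second, the user must differ from the sender on almost all active sites. We obtain this recursively, from the same guarantee for a larger number of active sites. One step shows that the two users differ somewhere in a small random selection of their data. A second step encodes that selection along another axis, and spreads the difference over almost all of the new active sites.

\subsection{Parameters and messages}
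Let $h_0$ be larger than a suitable absolute constant, with $\log h_0$ a power of two, and put $h_{s+1}=h_s^{64}$. Let $L\ge h_1^{1280}$ be a power of two. Choose $T\ge1$ so that $n=h_T^{256}$ satisfies $n^5\le L<n^{320}$. Put
\[
\Delta_s=h_s^{-2^{16}},\qquad k_s=h_s^{56}\sqrt n\quad(s<T),\qquad k_T=n .
\]
Every partition below is into equal parts and is fixed in advance.

A \emph{message} is a list of polynomials of degree less than $n/h_0$ over $\FF_n$. The elements of $\FF_n$ are the \emph{sites}. The \emph{letter} of a message at site $c$ is the list of values at $c$. A message of $L'$ bits has letters of $h_0L'/n$ bits. Two distinct messages of the same length have equal letters at fewer than $n/h_0$ sites.

We build a tree with levels $0,\dots,T$. Each user has a message of $L_u$ bits at each node $u$. The $2^L$ users are identified with their $L$-bit messages at the root. A node $u$ at level $s<T$, with $h=h_s$, has $h$ \emph{part} children $u_1,\dots,u_h$ and one \emph{sample} child $u_0$. Their messages are defined as follows.

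\emph{Parts.} Split the list at $u$ into $h$ sublists, and each sublist into batches of $n/h_0$ polynomials. For a batch $p_0,p_1,\dots$, write
\[
F(\xi,\zeta)=\sum_ap_a(\zeta)\,\xi^a=\sum_ap^*_a(\xi)\,\zeta^a .
\]
The message at $u_m$ lists the polynomials $p_a^*$ from all batches of the $m$-th sublist. Thus $L_{u_m}=L_u/h$.

\emph{Sample.} Split the sites into $h^{44}$ sets, and each set into $h^4$ groups. Choose one group from each set, uniformly and independently. The union $\cE_u$ of the chosen groups is the \emph{selection} of $u$. It has $n/h^4$ sites and at most $\exp(h^{45})$ possible values. The message at $u_0$ lists the polynomials $F(c,\zeta)$, for all batches of all sublists and all $c\in\cE_u$, in a fixed order. Thus $L_{u_0}=h_0L_u/h^4$.

The root list has at least $n^3$ polynomials, and lists shrink by a factor of at most $\prod_{s<T}h_s^4\le n$ along a path. So every list has at least $n^2$ polynomials. All sizes are powers of two, and hence all the divisions above are exact.

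\begin{lemma}[The tree]\label{lm:tree}
For two users and an internal node $u$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item If their messages at $u$ differ, so do their messages at some part child.
\item If their letters at a part child differ at a site of $\cE_u$, their messages at $u_0$ differ.
\item If their letters at $u_0$ differ at a site $c$, so do their letters at $u$.
\end{enumerate}
Moreover, level $s+1$ has at most $h_s^2$ nodes, and $\sum L_u\le2L$ over the nodes of any one level.
\end{lemma}
\begin{proof}
The passage from $(p_a)$ to $(p^*_a)$ transposes a matrix of coefficients, which gives (a). The values $p_a^*(c)$ are the coefficients of $F(c,\zeta)$, which gives (b). Each value $F(c',c)$ is a linear combination of the values $p_a(c)$, which gives (c). The two counts follow from $\prod_{r\le s}(h_r+1)\le h_s^2$ and $\prod_r(1+h_0/h_r^4)\le2$.
\end{proof}

\subsection{Registers and shifts}
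Let $u$ be a node at level $s$. Split the sites into $k_s$ \emph{blocks}, and choose one site from each block, uniformly and independently. These sites form the \emph{active set} $\cA_u$. Table~\ref{tab:nodes} gives $u$ a code, a strength $\sigma$, a threshold $\rho$ and a \emph{return set} $\cB_u$. In every case $\sigma\le h_s$.

\begin{table}[ht]
\caption{The three types of node. For a node other than the root, $p$ is its parent and $h=h_{s-1}$.}
\label{tab:nodes}
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline
\textbf{Type} & \textbf{Code} & $D_u$ & $\sigma$ & $\rho$ & $\cB_u$\\ \hline
root & sharp, with parameter $h_0$ & $h_0^3L$ & $1/h_0$ & none & $\emptyset$\\ \hline
part & compact, with parameter $h$ & $8h_0L_u/\log h$ & $h^8$ & $h$ & $\cE_p$\\ \hline
sample & sharp, with parameter $h$ & $h_0h^2L_u$ & $h^{26}$ & $h^{24}$ & $\cA_p$\\ \hline
\end{tabular}
\end{table}

Let $v_c(i)\in\RR^{d_u}$ be the code vector of the letter of user $i$ at site $c$, and put $D_u=nd_u$. Note that $d_u\le L<h_T^{81920}$, so
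\begin{equation}\label{eq:fine}
\sqrt{d_u}\,\Delta_T\le h_T^{-2}.
\end{equation}
Fix the sender $j$ and $\lambda$. Write $v_c=v_c(j)$. Put $\tilde v_c=\lambda v_c$ at the root and $\tilde v_c=v_c$ elsewhere. With independent seeds, define
\[
z^r_c=\rd_{\Delta_r}(\tilde v_c)\quad(c\in\cA_u,\ s\le r\le T),\qquad
\bar z_c=\rd_{\Delta_s^2}\Big(\frac{\sigma\sqrt n}{|\cB_u|}\,v_c\Big)\quad(c\in\cB_u).
\]
The node has two kinds of registers. All of them are made of independent standard Gaussian vectors in $\RR^{d_u}$.

\emph{Auxiliary registers.} For each $r$ with $s\le r<T$, split every block into \emph{bundles} of $h_r$ sites. This is possible because a block has at least $h_T$ sites when $s<T$. Register $r$ has one vector per bundle. A bundle is active if it contains an active site $c$, which is then unique. The sender shifts the vector of that bundle by
\[
h_r^3\,(z_c^{r+1}-z_c^r).
\]

\emph{Main register.} This register has one vector per site. The sender shifts the vector at site $c$ by
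\begin{equation}\label{eq:shift}
b_c=\frac{\sigma\sqrt n}{k_s}\,z^s_c\,\one[c\in\cA_u]-\bar z_c\,\one[c\in\cB_u].
\end{equation}
We call the two terms the forward and the backward shift. Apart from sign, each has mean $\sigma v_c/\sqrt n$ at a node other than the root. The factor $\sigma\sqrt n/k_s$ is a power of two in $[\Delta_s,1]$, so the coordinates of $b_c$ are multiples of $\Delta_s^2$.

Each register is read twice. Its \emph{row value} is read before the shift, and its \emph{symbol value} after the shift. Auxiliary register $r$ is read by rounding every coordinate to the nearest multiple of $\Delta_{r+1}$. The main registers of the root and of the sample nodes are read to the nearest multiple of $\Delta_s^2$. In these cases the symbol value is exactly the row value plus the shift.

\subsection{Shared memory}
Reading the main registers of part nodes in the same way would cost on the order of $L$ bits at every level, and the number of levels is unbounded. Instead, a part node takes its fractional digits from bits that the preceding part has already used.

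Put $w_s=2^{17}\log h_s$, so that $2^{-w_s}=\Delta_s^2$, and put $C_0=2^{26}h_0$. A part node $u$ at level $s$ satisfies $D_uw_s=C_0L_u$. Every node $u$ gets a bit array $I_u$.
\begin{itemize}
\item For a leaf, $I_u$ has $C_0L_u$ bits.
\item For an internal node, $I_u$ is the concatenation of a spare array of $C_0L_{u_1}$ bits and the arrays $I_{u_1},\dots,I_{u_h}$.
\end{itemize}
The arrays of the root and of the sample nodes are pairwise disjoint, and together they form the \emph{memory}. Initially the memory is uniformly random. By induction $|I_u|\ge C_0L_u$, and all array lengths are multiples of $w_T$.

The \emph{pad} of $u_1$ is the spare array. For $m\ge2$, the pad of $u_m$ is the first $C_0L_{u_m}$ bits of $I_{u_{m-1}}$. The pad of a part node at level $s$ is cut into words of $w_s$ bits, one for each coordinate of its main register. Each word is read as a binary fraction in $\RR/\ZZ$.

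To \emph{run} an internal node $u$, do the following for $m=1,\dots,h$ in turn. Run $u_m$, and then add the shift \eqref{eq:shift} of $u_m$ to its pad, word by word modulo $1$. Running a leaf does nothing. The sender runs the root and every sample node.

For a part node $u$, let $\omega_u(i)$ be the content of its pad just before its addition, when the sender is $i$. The pad of $u_1$ is untouched at that moment. The pad of $u_m$, for $m\ge2$, has been changed only by the run of $u_{m-1}$. Hence, for fixed randomness,
\begin{equation}\label{eq:causal}
\omega_{u_m}(i)=\omega_{u_m}(j)\quad\text{if $m=1$, or if $i$ and $j$ have the same message at $u_{m-1}$.}
\end{equation}

For $\gamma\in\RR$ and $\omega\in\RR/\ZZ$, let $[\gamma]_\omega$ be the point of $\omega+\ZZ$ nearest to $\gamma$. We apply this coordinatewise. Let $G$ be the main register of a part node $u$, and let $b$ be its shift. Its symbol value is $[G+b]_{\omega^*}$, where $\omega^*$ is the final content of the pad. Its row value depends on the user who reads it, and equals $[G]_{\omega_u(i)}$ for user $i$.

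\subsection{Rows, symbols and acceptance}
The row $X$ consists of all selections, active sets, seeds and Gaussian vectors, together with the initial memory. These are independent of each other, and their law does not involve $j$ or $\lambda$. The symbol $Y(X,j,\lambda)$ is the list of the symbol values of all registers. Let $P$ be the law of this list when nothing is shifted and the memory is uniform.

Fix a node $u$ at level $s$ and a user $i$. Let $g_c$ be the value of the main register at site $c$. Let $g^r_c$ be the value of auxiliary register $r$ on the bundle containing $c$. Define
\[
\varphi_u(i)=\frac1{\sqrt n}\sum_c\ip{v_c(i)}{g_c},\qquad \Psi^r_u(i)=\sum_c|\ip{v_c(i)}{g^r_c}| .
\]
A second argument $X$ or $Y$ says whether row values or symbol values are used. Let $\psi^r_u(i)$ be the mean of $\Psi^r_u(i)$ under $P$. Let $\Lambda^r_u(i)$ be the part of $\Psi^r_u(i)$ that comes from sites in active bundles.

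The row accepts $i$ if, for all $u$ and $r$,
\begin{equation}\label{eq:rowtest}
\Psi^r_u(i;X)\ge\psi^r_u(i)-k_sh_r,\qquad \Lambda^r_u(i;X)\le3k_sh_r,\qquad |\varphi_u(i;X)|\le\rho .
\end{equation}
The message of $i$ at $u$ depends on the selections of the ancestors of $u$. The row uses its own selections, but the symbol does not contain them. The symbol therefore accepts $i$ if, for all $u$ and $r$ and \emph{for every possible value of these selections},
\begin{equation}\label{eq:symboltest}
\Psi^r_u(i;Y)\le\psi^r_u(i)+k_sh_r,\qquad |\varphi_u(i;Y)|\le\rho .
\end{equation}
The condition on $\varphi_u$ is omitted at the root. There $\varphi$ defines the phases instead:
\[
\theta_X(i)=h_0\,\varphi_{\mathrm{root}}(i;X)\bmod1,\qquad \theta_Y(i)=h_0\,\varphi_{\mathrm{root}}(i;Y)\bmod1 .
\]

\section{Analysis of the construction}\label{sec:analysis}
Throughout this section the sender $j$ and the value $\lambda$ are fixed.

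\subsection{The distribution of the symbol}
\begin{lemma}[Entropy]\label{lm:entropy}
The entropy of $P$ is $O(h_0^4L)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:tree}, the memory has at most $2C_0L(1+\sum_s1/h_s)=O(h_0L)$ bits. Given the memory, the main register of a part node has entropy $O(1)$ per coordinate, since only an integer part remains unknown.

A Gaussian rounded to a mesh $\Delta\le1/2$ has entropy $O(\log(1/\Delta))$. So the auxiliary registers of any node $u$ have entropy $O(\sum_r(D_u/h_r)\log h_r)=O(D_u)$. In total, a part node adds $O(D_u)$ bits, and any other node at level $s$ adds $O(D_u\log h_s)$.

At level $s+1$, the $D_u$ sum to at most $16h_0L/\log h_s$ over part nodes and to at most $2h_0^2L/h_s^2$ over sample nodes. Since $\log h_s=64^s\log h_0$, the resulting series over $s$ converge. The root adds $O(h_0^3L\log h_0)$.
\end{proof}

\begin{lemma}[The symbol hides the sender]\label{lm:tv}
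The law of $Y(X,j,\lambda)$ is within total variation distance $O(1/h_0)$ of $P$.
\end{lemma}
\begin{proof}
The symbol is a fixed function of the final memory and the shifted Gaussian vectors. Once the selections, active sets and seeds are fixed, the runs act on the memory as a bijection. So the final memory is uniform and independent of the shifted Gaussians. It remains to show that the shifted Gaussians are close in law to unshifted ones. We replace pieces of the shift by their means, one piece at a time.

\emph{Step 1: active sets.} Condition on all selections and on the seeds for the backward shifts of part nodes. For a node $u$ at level $s$, consider the piece of the shift that is driven by $\cA_u$. It consists of the auxiliary shifts of $u$, the forward shift of $u$ and, if $u$ is internal, the backward shift of $u_0$. These pieces are independent for different $u$.

Apply Lemma~\ref{lm:hiding} with one summand per block, so that $k=k_s$ and $Q=n/k_s$. The vector $a_c$ holds the unrounded forward and backward shifts at site $c$. Its norm does not depend on $c$, and
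\[
\tau\le2h_s^{52}\,n/k_s^2 .
\]
The noise has one component in each auxiliary register $r$, with $W_r=h_r$ and $\eta_r=2h_r^6\Delta_r$. It has at most two further components in main registers, each with class size $1$ and bound $\Delta_s$. The vectors $q$ are the code vectors. Different coordinates $t$ use different seeds, so condition 3 holds. We get $\eta\le h_s^8\Delta_s$. Since $\sqrt{k/Q}=k_s/\sqrt n$ lies between $h_s^{56}$ and $h_s^{128}$, replacing this piece by its mean costs $O(h_s^{-4})$ in total variation.

After all these replacements the auxiliary registers have zero shift. So do the main registers of sample nodes, where the forward and backward means cancel. The root has the fixed shift $\sigma\lambda v_c/\sqrt n$ at each site. A part node has the shift $\sigma v_c/\sqrt n-\bar z_c\one[c\in\cB_u]$.

\emph{Step 2: selections.} Remove the conditioning, and treat the internal nodes from the deepest level upwards. Let $u$ be at level $s$, with $h=h_s$. When $u$ is treated, the only remaining shifts that depend on $\cE_u$ are those of its part children. Condition on everything except $\cE_u$ and the seeds of these backward shifts.

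Apply Lemma~\ref{lm:hiding} with $k=h^{44}$ and $Q=h^4$, the choices being the groups. The vector $a_c$ holds the unrounded backward shifts on group $c$ in all $h$ part children. Hence
\[
\tau=h\cdot\frac n{h^{48}}\cdot\frac{h^{24}}n=h^{-23}.
\]
There is one noise component, with class size $1$, $\eta=\Delta_{s+1}^2$ and $q_c=-a_c$. The replacement costs $O(h^{-3})$ and leaves the part children with zero shift.

Level $s$ has at most $h_s$ nodes, so the two steps cost $O(\sum_sh_s^{-2})$ in total. Only the shift at the root remains. It has norm $\sigma\lambda\le1/h_0$, and removing it costs $O(1/h_0)$.
\end{proof}

\begin{lemma}[Acceptance]\label{lm:accept}
Both $X$ and $Y(X,j,\lambda)$ accept $j$ with probability $1-O(1/h_0)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:tv}, we may draw the symbol from $P$. Fix the selections, active sets and seeds. The value of each register is then nearly Gaussian, both in the row and under $P$. For a part node, this is because the pad is uniform and independent of the Gaussians.

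The sum $\Psi^r_u$ has $n/h_r$ independent bundle terms, each of sub-Gaussian norm $O(h_r)$. The sum $\Lambda^r_u$ has $k_s\le n/h_r$ such terms, and its mean is at most $2k_sh_r$. By \eqref{eq:hoeffding}, each test on these sums fails with probability at most
\[
2\exp(-\kappa k_s^2h_r/n)=2\exp(-\kappa h_s^{112}h_r).
\]
A test on $\varphi_u$ fails with probability at most $2\exp(-\kappa\rho^2)$.

It remains to count the selections in \eqref{eq:symboltest}. A node at level $s\ge1$ has at most $\exp(2h_{s-1}^{45})\le\exp(h_s)$ possible messages for $j$. This is enough for the tests on $\Psi^r_u$, and for $\varphi_u$ at a sample node, where $\rho^2=h_{s-1}^{48}$. The message at a part node does not depend on the selection of its parent. It therefore has at most $\exp(h_{s-1})$ possibilities, while $\rho^2=h_{s-1}^2$. A union bound over all tests and nodes completes the proof.
\end{proof}

\subsection{The effect of the shifts on other users}
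\begin{lemma}[Sparse shifts act like dense ones]\label{lm:transfer}
If both $X$ and $Y$ accept $i$, then every node $u$ at level $s$ satisfies
\[
\frac1{k_s}\sum_{c\in\cA_u}\big|\ip{v_c(i)}{z^s_c-\tilde v_c}\big|\le\frac1{h_s}.
\]
\end{lemma}
\begin{proof}
Fix $r$ with $s\le r<T$, and drop $u$, $r$ and $i$ from $\Psi$ and $\Lambda$. Inactive bundles are not shifted, so $\Lambda(Y)-\Lambda(X)=\Psi(Y)-\Psi(X)$. By \eqref{eq:rowtest} and \eqref{eq:symboltest},
\[
h_r^3\sum_{c\in\cA_u}\big|\ip{v_c(i)}{z_c^{r+1}-z_c^r}\big|\le\Lambda(Y)+\Lambda(X)=\Psi(Y)-\Psi(X)+2\Lambda(X)\le8k_sh_r .
\]
Also $\|z^T_c-\tilde v_c\|\le h_T^{-2}$ by \eqref{eq:fine}. Summing over $r$ bounds the average by $\sum_{r\ge s}8h_r^{-2}+h_T^{-2}\le1/h_s$.
\end{proof}

At the root and at sample nodes, the difference $\varphi_u(i;Y)-\varphi_u(i;X)$ is exactly
\[
\delta_u(i)=\frac1{\sqrt n}\sum_c\ip{v_c(i)}{b_c}.
\]
At a part node, later additions disturb the pad. The next lemma shows that they do little harm.

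\begin{lemma}[Sharing the memory]\label{lm:memory}
Let $u$ be a part node at level $s+1$, and put $h=h_s$. With probability at least $1-h^{-3}$, every user $i$ with $\omega_u(i)=\omega_u(j)$ satisfies
\[
|\varphi_u(i;Y)-\varphi_u(i;X)-\delta_u(i)|\le h^5 .
\]
\end{lemma}
\begin{proof}
Write $\omega=\omega_u(j)$ and $\omega^*=\omega+b+e$, where the coordinates of $e$ lie in $[-1/2,1/2]$. After the addition of $u$, its pad is changed only by the next siblings of those ancestors that are reached from $u$ through part nodes. There is at most one such node $u'$ at each level $t$ with $1\le t\le s$.

The words of $u'$ are aligned subwords of the words of $u$. Adding a nonzero multiple $a$ of $2^{-w_t}$ to a subword moves the long word by at most $|a|$ in $\RR/\ZZ$. Indeed, the long word moves by $a$ if the subword is the leading one, and by less than $2^{-w_t}$ otherwise. So $\|e\|_1$ is at most the sum of the $\ell_1$-norms of the shifts of these nodes.

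Roundings are nonnegative and unbiased. By \eqref{eq:shift}, the shift of $u'$ therefore has expected $\ell_1$-norm at most $2h_{t-1}^8\sqrt{D_{u'}}$. Since $L_{u'}=L_uh_t\cdots h_s$, we have $D_{u'}\le h^2D_u$. Summing over $t$ gives $\E\|e\|_1\le4h^{9/8}\sqrt{D_u}$.

Next, $[G+b]_{\omega^*}=b+[G]_{\omega+e}$, and $(\omega,e)$ is independent of $G$. In coordinate $t$, the difference $[G]_{\omega+e}-[G]_\omega$ equals $e_t$ unless $G_t\bmod1$ falls in a certain arc of length $|e_t|$. This has probability at most $2|e_t|$, and the difference is then at most $1$ in absolute value. Hence $\E\|[G]_{\omega+e}-[G]_\omega\|_1\le3\,\E\|e\|_1$.

The entries of the compact code are at most $\sqrt{2/d_u}$. So, for all the users in question, the error in the lemma is at most $\sqrt{2/D_u}\,\|[G]_{\omega+e}-[G]_\omega\|_1$. This variable has mean at most $h^2$, and Markov's inequality applies.
\end{proof}

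Call the outcome \emph{good} if the conclusion of Lemma~\ref{lm:memory} holds at every part node, and in addition
\begin{align}
\frac1{\sqrt n}\sum_{c\in\cB_u}\ip{v_c}{\bar z_c}&\ge\sigma-1&&\text{at every part node,}\label{eq:good1}\\
\frac1{\sqrt n}\sum_{c\in\cB_u}\Big|\ip{v_c}{\bar z_c}-\frac{\sigma\sqrt n}{|\cB_u|}\Big|&\le1&&\text{at every sample node.}\label{eq:good2}
\end{align}
At level $s$, the variables $\ip{v_c}{\bar z_c}$ are independent given the selections and active sets. Each has mean $\sigma\sqrt n/|\cB_u|$ and variance at most $\Delta_s^4$. So \eqref{eq:good1} fails with probability at most $\Delta_s^4$, by Chebyshev's inequality. By Markov's inequality, \eqref{eq:good2} fails with probability at most $h_{s-1}^{56}\Delta_s^2$. Since level $s+1$ has at most $h_s^2$ nodes, the outcome is good with probability $1-O(1/h_0)$.

\begin{lemma}[Distance on the active set]\label{lm:distance}
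Suppose the outcome is good and both $X$ and $Y$ accept $i$. Let $u$ be a node at level $s$ where $i$ and $j$ have different messages. Then the fraction $\pi_u$ of sites in $\cA_u$ at which their letters differ satisfies
\[
\pi_u\ge1-\frac1{h_0}-\sum_{r=s}^{T-1}\frac{10}{h_r}\ge1-\frac{12}{h_0}.
\]
\end{lemma}
\begin{proof}
We use induction from the leaves. At a leaf every site is active, and the claim is the distance of the Reed--Solomon code. Now let $u$ be internal and put $h=h_s$.

\emph{The messages at $u_0$ differ.} By Lemma~\ref{lm:tree}(a), there is a first part child $u_m$ at which the messages differ. By \eqref{eq:causal}, $\omega_{u_m}(i)=\omega_{u_m}(j)$. By induction, $\pi_{u_m}\ge1/2$. Suppose that the letters of $i$ and $j$ at $u_m$ agree on all of $\cE_u=\cB_{u_m}$. Bound the forward shift by Lemmas~\ref{lm:codes} and~\ref{lm:transfer}, and the backward shift by \eqref{eq:good1}. This gives
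\[
\delta_{u_m}(i)\le h^8\Big(1-\frac1{4h^2}+\frac1{h_{s+1}}\Big)-(h^8-1)\le-\frac{h^6}4+2 .
\]
By Lemma~\ref{lm:memory}, $\varphi_{u_m}(i;Y)-\varphi_{u_m}(i;X)\le-h^6/4+2+h^5<-2h$. But both terms have absolute value at most $h$, because $i$ is accepted. So the letters differ somewhere in $\cE_u$. By Lemma~\ref{lm:tree}(b), the messages at $u_0$ differ.

\emph{The difference reaches $\cA_u$.} The induction hypothesis now applies to $u_0$. Let $\pi'$ be the fraction of sites in $\cA_u=\cB_{u_0}$ at which the letters of $i$ and $j$ at $u_0$ differ. At those sites $\ip{v_c(i)}{\bar z_c}\ge0$, as all vectors are nonnegative. At the other sites of $\cA_u$ we have $v_c(i)=v_c$, and \eqref{eq:good2} applies. Bounding the forward shift as before, we get
\[
-2h^{24}\le\delta_{u_0}(i)\le h^{26}\Big(1-\pi_{u_0}+\frac8h+\frac1{h_{s+1}}\Big)-\big(h^{26}(1-\pi')-1\big).
\]
The first inequality holds because $i$ is accepted. It follows that $\pi'\ge\pi_{u_0}-10/h$. Finally, $\pi_u\ge\pi'$ by Lemma~\ref{lm:tree}(c).
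\end{proof}

\begin{theorem}[Models of logarithmic entropy]\label{th:construction}
The construction of Section~\ref{sec:construction} is a $(2^L,O(h_0^4L),O(1/h_0))$-model.
\end{theorem}
\begin{proof}
Lemma~\ref{lm:entropy} bounds the entropy, and Lemma~\ref{lm:tv} gives P1.

For P2, note that $\varphi_{\mathrm{root}}(j;X)$ is a standard Gaussian plus a rounding error of mean zero and variance at most $\Delta_0^4$. This error is at most $h_0^{-2}$ in absolute value with probability $1-O(1/h_0)$. Also, $h_0$ times a standard Gaussian is within total variation distance $O(1/h_0)$ of uniform modulo $1$.

For P3, with probability $1-O(1/h_0)$ the outcome is good and, by Lemma~\ref{lm:accept}, both $X$ and $Y$ accept $j$. Let $i$ be any user accepted by both. At the root,
\[
\theta_Y(i)-\theta_X(i)=\frac1{k_0}\sum_{c\in\cA_{\mathrm{root}}}\ip{v_c(i)}{z_c^0}\pmod 1 .
\]
By Lemma~\ref{lm:transfer}, the right side is within $1/h_0$ of $\lambda$ times the average of $\ip{v_c(i)}{v_c}$ over the active sites. This average is $1$ for $i=j$. For $i\ne j$ it lies in $[0,20/h_0]$, by Lemmas~\ref{lm:codes} and~\ref{lm:distance}. So the triple is clean with parameter $O(1/h_0)$.
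\end{proof}

\section{Results}\label{sec:results}
\subsection{Coded caching}
\begin{theorem}[Polynomial subpacketization]\label{th:main}
For every $\mu\in(0,1)$ and $\eps>0$ there is a constant $C=C(\mu,\eps)$ with the following property. For every $K\ge2$ there is a $(K,f,Z,S)$ PDA with
\[
\frac Zf\le\mu,\qquad \frac Sf\le\frac{1-\mu}\mu+\eps,\qquad f\le K^C .
\]
Hence, for any number of files, there is a coded caching scheme for $K$ users with $M/N\le\mu$, rate at most $(1-\mu)/\mu+\eps$ and subpacketization at most $K^C$.
\end{theorem}
\begin{proof}
Choose $\mu'<\mu$ with $(1-\mu')/\mu'\le(1-\mu)/\mu+\eps/2$. Choose $\eps'$ so small that Theorem~\ref{th:model}, applied with $\mu'$ and $\eps'$, gives the required bounds on $Z/f$ and $S/f$. Then choose $h_0$ so that the error in Theorem~\ref{th:construction} is at most $\eps'$.

For large $K$, let $L$ be the least power of two with $2^L\ge K$, and keep $K$ of the $2^L$ users. Since $L<2\log K$, the entropy is $O(h_0^4\log K)$. Theorem~\ref{th:model} then gives $f\le K^C$, with $C$ depending only on $\mu$ and $\eps$. For the finitely many smaller $K$, delete columns from a fixed larger PDA and increase $C$. The last statement follows from Theorem~\ref{th:yan}.
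\end{proof}

The rate cannot be improved asymptotically under uncoded placement. With $N\ge K$ and $M/N\le\mu$, every such scheme has $R\ge K(1-\mu)/(1+K\mu)$, whatever its subpacketization \cite{WTP,YMA}. This bound tends to $(1-\mu)/\mu$. On the other side, a PDA with fixed memory ratio below $1$ and bounded rate cannot have $f=O(K)$ \cite{SZG}.

\subsection{Ruzsa--Szemer\'edi graphs}
\begin{corollary}[Polynomially many induced matchings]\label{cor:RS}
For every $\eps\in(0,1/2)$ there is $\alpha>0$ such that, for all large $m$, some bipartite graph with $m$ vertices on each side has its edges partitioned into at least $m^\alpha$ induced matchings, each of size at least $(1/2-\eps)m$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{th:main} with $\mu=1/2$, $\alpha=1/(2C)$ and $K=\lceil m^\alpha\rceil$. Then $f=O(\sqrt m)$, where the constant depends on $\eps$, and $S\le(1+\eps)f$. Join row $x$ to an integer whenever that integer appears in row $x$. By C3, an integer appears at most once in any row or column. So the columns partition the edges into $K$ matchings, each of size $f-Z\ge f/2$.

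Suppose that the matching of column $j$ covers row $x$ and also an integer that appears in $(x,i)$, with $i\ne j$. Then C3 makes $(x,j)$ a star, which is a contradiction. So each matching is induced. Take $\lfloor m/((1+\eps)f)\rfloor$ disjoint copies of this graph, merge corresponding matchings, and add isolated vertices.
\end{proof}

In terms of the total number $n=2m$ of vertices, these matchings have size $(1/4-\eps/2)n$. The constant $1/4$ is best possible, because a graph that splits into induced matchings of size $n/4$ has only $O(\log n)$ of them \cite{FHS}.

Corollary~\ref{cor:RS} can replace the graphs of \cite{FLN,GKK} in reductions that use them as a black box. In particular, it confirms the hypothesis under which the streaming lower bound of \cite{AS} was proved (see \cite{LNNS}). It also shows that the Ruzsa--Szemer\'edi term in the update time of the dynamic matching algorithm of \cite{AKK} is polynomial in the number of vertices (see \cite{Pratt}).

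\section{Conclusion}\label{sec:conclusion}
We showed that PDAs approach the Maddah-Ali--Niesen rate with polynomial subpacketization at every memory ratio. The same construction gives graphs with polynomially many induced matchings of linear size. It is randomized, and we made no attempt to reduce its very large exponent. The best exponent remains open. In particular, we do not know whether a constant rate is possible with subpacketization $K^{1+o(1)}$, or whether the ideas used here can help for moderate $K$.

\begin{thebibliography}{99}
\bibitem{MN} M.~A. Maddah-Ali and U.~Niesen, ``Fundamental limits of caching,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~5, pp. 2856--2867, 2014.
\bibitem{WTP} K.~Wan, D.~Tuninetti, and P.~Piantanida, ``On the optimality of uncoded cache placement,'' in \emph{Proc. IEEE ITW}, 2016, pp. 161--165.
\bibitem{YMA} Q.~Yu, M.~A. Maddah-Ali, and A.~S. Avestimehr, ``The exact rate-memory tradeoff for caching with uncoded prefetching,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~2, pp. 1281--1296, 2018.
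\bibitem{YCTC} Q.~Yan, M.~Cheng, X.~Tang, and Q.~Chen, ``On the placement delivery array design for centralized coded caching scheme,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~9, pp. 5821--5833, 2017.
\bibitem{SZG} C.~Shangguan, Y.~Zhang, and G.~Ge, ``Centralized coded caching schemes: A hypergraph theoretical approach,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~8, pp. 5755--5766, 2018.
\bibitem{AMS} N.~Alon, A.~Moitra, and B.~Sudakov, ``Nearly complete graphs decomposable into large induced matchings and their applications,'' \emph{J. Eur. Math. Soc.}, vol.~15, pp. 1575--1596, 2013.
\bibitem{STD} K.~Shanmugam, A.~M. Tulino, and A.~G. Dimakis, ``Coded caching with linear subpacketization is possible using Ruzsa-Szem\'eredi graphs,'' in \emph{Proc. IEEE ISIT}, 2017, pp. 1237--1241.
\bibitem{AST} V.~R. Aravind, P.~K. Sarvepalli, and A.~Thangaraj, ``Lifting constructions of PDAs for coded caching with linear subpacketization,'' arXiv:2007.07475.
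\bibitem{YCWC} Y.~Yang, M.~Cheng, K.~Wan, and G.~Caire, ``A new construction structure on coded caching with linear subpacketization: Non-half-sum Latin rectangle,'' arXiv:2601.10505, 2026.
\bibitem{WPCWC} J.~Wang, G.~Pang, M.~Cheng, J.~Wu, and X.~Cao, ``Coded caching with linear subpacketization via Hamming distance and linear codes,'' arXiv:2611.37824, 2026.
\bibitem{SCS} W.~Song, K.~Cai, and L.~Shi, ``Coded caching with polynomial subpacketization,'' arXiv:2001.07020, 2020.
\bibitem{RS} I.~Z. Ruzsa and E.~Szemer\'edi, ``Triple systems with no six points carrying three triangles,'' in \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J. Bolyai, vol.~18, 1978, pp. 939--945.
\bibitem{FLN} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky, ``Monotonicity testing over general poset domains,'' in \emph{Proc. STOC}, 2002, pp. 474--483.
\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna, ``On the communication and streaming complexity of maximum bipartite matching,'' in \emph{Proc. SODA}, 2012.
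\bibitem{CF} D.~Conlon and J.~Fox, ``Graph removal lemmas,'' in \emph{Surveys in Combinatorics 2013}; arXiv:1211.3487.
\bibitem{LNNS} Y.~P. Liu, K.~Naidu, H.-A. Nguyen, and J.~Sundaresan, ``An unconditional space-approximation lower bound for semi-streaming matching,'' arXiv:2610.36577, 2026.
\bibitem{Behrend} F.~A. Behrend, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Nat. Acad. Sci. USA}, vol.~32, pp. 331--332, 1946.
\bibitem{IS} Y.~I. Ingster and I.~A. Suslina, \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.
\bibitem{Schuchman} L.~Schuchman, ``Dither signals and their effect on quantization noise,'' \emph{IEEE Trans. Commun. Technol.}, vol.~12, no.~4, pp. 162--165, 1964.
\bibitem{Vershynin} R.~Vershynin, \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{FHS} J.~Fox, H.~Huang, and B.~Sudakov, ``On graphs decomposable into induced matchings of linear sizes,'' \emph{Bull. London Math. Soc.}, vol.~49, 2017; arXiv:1512.07852.
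\bibitem{AS} S.~Assadi and J.~Sundaresan, ``Hidden permutations to the rescue: Multi-pass streaming lower bounds for approximate matchings,'' in \emph{Proc. FOCS}, 2023.
\bibitem{AKK} S.~Assadi, S.~Khanna, and P.~Kiss, ``Improved bounds for fully dynamic matching via ordered Ruzsa-Szemer\'edi graphs,'' in \emph{Proc. SODA}, 2025, pp. 2971--2990.
\bibitem{Pratt} K.~Pratt, ``A note on ordered Ruzsa-Szemer\'edi graphs,'' in \emph{Proc. SOSA}, 2026, pp. 352--354.
\end{thebibliography}
\end{document}
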